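\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{framed}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}

\newcommand{\bits}{\{-1,1\}}
\newcommand{\bn}{\bits^n}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Desc}{\mathrm{Desc}}
\newcommand{\Abv}{\mathrm{Above}}
\newcommand{\Dyes}{\mathcal{D}_{yes}}
\newcommand{\Dno}{\mathcal{D}_{no}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Testing $k$-monotonicity is easier than learning}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
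A Boolean function on $\bn$ is $k$-monotone if it alternates at most $k$ times along every increasing chain. Testing ordinary monotonicity ($k=1$) takes about $\sqrt n$ queries. For each $k\ge2$, the best known testers make $2^{\tilde O(\sqrt n)}$ queries, which is essentially the cost of learning the function.

{\bf Upper bound:} For every fixed $k$ and $\eps$ we give an adaptive one-sided tester that makes $2^{\tilde O(n^{1/4})}$ queries. Non-adaptive one-sided testers are known to need $2^{\Omega(\sqrt n)}$. If two-sided error is allowed, our tester can be made non-adaptive. The same bounds hold for testing intersecting families, and when any fraction of the function's values is erased.

{\bf Lower bounds:} Non-adaptive two-sided testers need $2^{\Omega(n^{1/4})}$ queries for every $k\ge2$, so the non-adaptive query complexity is $2^{\tilde\Theta(n^{1/4})}$. We also show that local correction of monotonicity, a natural alternative route to such testers, needs $2^{\Omega(\sqrt n)}$ adaptive queries. This matches the known corrector.
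\end{abstract}

\section{Introduction}

How many queries does it take to tell a monotone Boolean function from one that is far from monotone? The question goes back to Goldreich {\it et al.}~\cite{GGL+00}. Chen, Servedio and Tan~\cite{CST14} proved the first polynomial lower bound for non-adaptive two-sided testers, and they improved the $o(n)$-query tester of~\cite{CS13}. The gap they left is now almost closed: $\tilde O(\sqrt n)$ queries suffice~\cite{KMS18}, and $n^{1/2-c}$ are needed for every $c>0$, even adaptively~\cite{BB16,CWX17,CCC+25}.

All of these testers exploit the fact that a function far from monotone has many violated edges. The closest generalization of monotonicity offers nothing comparable. Write $\preceq$ for the coordinatewise order on $\bn$. A \emph{$k$-violation} of $f:\bn\to\bits$ is a sequence $x^{(0)}\preceq\cdots\preceq x^{(k)}$ with $f(x^{(j)})=(-1)^j$ for all $j$. The function is \emph{$k$-monotone} if it has no $k$-violation, so $1$-monotone means monotone. Canonne {\it et al.}~\cite{CGG+17} introduced the following task.
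\begin{quote}
{\it With oracle access to $f$, and with error probability at most $1/3$, accept if $f$ is $k$-monotone and reject if every $k$-monotone function differs from $f$ on more than $\eps2^n$ points.}
\end{quote}

Learning a $k$-monotone function takes $2^{\tilde\Theta(\sqrt n)}$ queries for fixed $k$ and small fixed $\eps$~\cite{BT96,BCO+15}. The tester of~\cite{CGG+17} also makes $2^{\tilde O(\sqrt n)}$ queries, and that paper asked whether much less is possible. Later work showed that the exponent $\sqrt n$ is unavoidable in two restricted models. Grigorescu, Kumar and Wimmer~\cite{GKW19} proved this for non-adaptive \emph{one-sided} testers (those that never reject a $k$-monotone function), and Black~\cite{Bla24} proved it for testers that see only random examples. To our knowledge no tester with $2^{o(\sqrt n)}$ queries was known for any $k\ge2$. We give one, and we show that its exponent is optimal for non-adaptive testers.

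\medskip
{\bf Our algorithm.} The main result is the following.

\begin{theorem}\label{thm:main}
For every $k\ge1$ and $\eps\in(0,1]$, $k$-monotonicity has
\begin{enumerate}
\item[(a)] an adaptive one-sided tester with $\exp\big(O(k^8\eps^{-7}n^{1/4}\log(nk/\eps))\big)$ queries, and
\item[(b)] a non-adaptive two-sided tester with $\exp\big((2k/\eps)^{O(k)}n^{1/4}\log n\big)$ queries.
\end{enumerate}
\end{theorem}

So either adaptivity or two-sided error is enough to get past the lower bound of~\cite{GKW19}. The theorem is a special case of a statement about arbitrary sets. Let $\mu$ be the uniform measure and let $A_0,\dots,A_k\subseteq\bn$. A \emph{chain} is a sequence $x^{(0)}\preceq\cdots\preceq x^{(k)}$ with $x^{(j)}\in A_j$. Sets $X_0,\dots,X_k$ form a \emph{cover} if every chain has $x^{(j)}\in X_j$ for some $j$. We call $A_0,\dots,A_k$ \emph{$\eps$-linked} if every cover has $\sum_j\mu(X_j)\ge\eps$.

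\begin{theorem}\label{thm:chain}
Suppose we have membership oracles for $A_0,\dots,A_k$. Within the query bounds of Theorem~\ref{thm:main}(a) and (b) respectively,
\begin{enumerate}
\item[(a)] an adaptive algorithm outputs a chain with probability at least $2/3$ if the sets are $\eps$-linked;
\item[(b)] a non-adaptive algorithm distinguishes $\eps$-linked sets from sets with no chain, with error probability at most $1/3$.
\end{enumerate}
\end{theorem}

Two other problems fit this framework. In \emph{erasure-resilient} testing~\cite{DRTV18} the oracle may answer ``erased'', and the tester must decide whether the remaining values extend to a function with the property or are $\eps$-far from doing so. A family of subsets of $[n]$ is \emph{intersecting} if any two members meet.

\begin{corollary}\label{cor:other}
The bounds of Theorem~\ref{thm:main} hold for erasure-resilient testing of $k$-monotonicity, with any fraction of erasures. With $k=1$ they hold for testing whether a family is intersecting.
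\end{corollary}

For intersecting families, Chen {\it et al.}~\cite{CDL+24b} proved non-adaptive lower bounds of $2^{\Omega(n^{1/4})}$ with two-sided error and $2^{\Omega(\sqrt n)}$ with one-sided error. Corollary~\ref{cor:other} matches the first and shows that adaptivity beats the second.

\medskip
{\bf Our lower bounds.} The exponent in Theorem~\ref{thm:main}(b) is tight up to the factor $\log n$.

\begin{theorem}\label{thm:lb}
There is a constant $c>0$ such that, for every fixed $k\ge2$, any non-adaptive two-sided tester for $k$-monotonicity with $\eps=c2^{-k}$ makes $2^{\Omega(n^{1/4})}$ queries.
\end{theorem}

One might hope to build such testers from a \emph{local corrector}, which gives query access to a monotone function close to its input. Lange, Rubinfeld and Vasilyan~\cite{LRV22} gave a corrector with $2^{\tilde O(\sqrt n)}$ queries. We show that it cannot be improved substantially.

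\begin{theorem}\label{thm:corr}
There is a constant $c>0$ with the following property. Suppose an algorithm, given a random seed $\omega$, a point $x$ and oracle access to $f$, makes at most $q$ adaptive queries and outputs a value $g_{f,\omega}(x)\in\bits$. Suppose also that
\begin{enumerate}
\item[(i)] for every $f$, the function $g_{f,\omega}$ is monotone with probability at least $1-c$, and
\item[(ii)] for every monotone $f$, we have $\Pr_{\omega,x}[g_{f,\omega}(x)\ne f(x)]\le c$.
\end{enumerate}
Then $q=2^{\Omega(\sqrt n)}$.
\end{theorem}

We do not determine the adaptive complexity of $k$-monotonicity. For fixed $k$ and $\eps$ it could still be polynomial in $n$. We have also not optimized the dependence on $k$ and $\eps$.

\subsection{The approach of our algorithm}

Chains can be built one link at a time if we can solve the following problem: given a set $A$ and a point $y$, find a point of $A$ below $y$. Searching the middle layers below $y$ costs $2^{\tilde O(\sqrt n)}$ queries. We need only an approximate solution, one that succeeds on most of some upset containing most of $A$.

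Think of $A$ as a distribution of mass, and let mass move up the edges of the cube until its density is monotone. The resulting density is the \emph{isotonic regression} of the original. All mass started in $A$, so a walk that follows the flow backwards from $y$ ends in $A$. The flow solves a non-negative least squares problem, and a gradient step for this problem is a local operation. Hence one value of the $t$-th iterate can be computed with $n^{O(t)}$ queries, in the manner of Parnas and Ron~\cite{PR07}.

With Nesterov's acceleration, $t$ is governed by the norm of the optimal flow times the norm of the divergence operator. The first factor is at most $1$. This is a dual form of the directed Poincar\'e inequalities of Ferreira Pinto and Fei~\cite{Fer24,FF25}. The second factor is $\sqrt n$, which would give nothing new. We lower it to about $n^{1/4}$ by using only flows that have been smoothed with noise of rate about $1/\sqrt n$.

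Such flows suffice only when the input density is itself smooth, whereas $A$ is arbitrary. We therefore replace $A$ by the probability that a random \emph{downward} move of about $\sqrt n$ steps lands in $A$. This function is smooth, it is positive only above points of $A$, and it gives every upset almost the same mass as $A$ does. The last property is a form of the noise stability of monotone functions~\cite{BT96}.

\subsection{The lower bound approach}

Both lower bounds use Talagrand's random DNFs, which~\cite{BB16} brought to monotonicity testing. Theorem~\ref{thm:lb} adapts the construction of~\cite{PRW22,CDL+24a}, in which a hidden set of action variables must be moved a long way without leaving a term. For Theorem~\ref{thm:corr} we splice two monotone functions so that the result looks like one of them from a point $x$ and like the other from a point $y\succeq x$.

\medskip
{\bf Organization of this paper.} Section~\ref{sec:alg} derives Theorems~\ref{thm:main} and~\ref{thm:chain} and Corollary~\ref{cor:other} from a proposition on approximate upward closures. That proposition is proved in Section~\ref{sec:closure}. Sections~\ref{sec:lb} and~\ref{sec:corr} contain the lower bounds.

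\subsection{Preliminaries}

We assume $n\ge2$, and in the lower bounds that $n$ is large. Norms and inner products of functions are taken in $L^2(\mu)$. An \emph{upset} is a set closed under moving up. We write $x\wedge y$ for the coordinatewise minimum, $x\circ y$ for the coordinatewise product, and $t_\pm=\max(\pm t,0)$.

The derivative $\partial_ig(x)=\frac12\big(g(x^{i\to1})-g(x^{i\to-1})\big)$ does not depend on $x_i$. With $\chi_S(x)=\prod_{i\in S}x_i$ and $\hat g(S)=\la g,\chi_S\ra$, we have $\sum_i\|\partial_ig\|^2=\sum_S|S|\hat g(S)^2$. The noise operator $T_{1-\sigma}$ multiplies $\hat g(S)$ by $(1-\sigma)^{|S|}$.

\begin{fact}\label{fact:extend}
A partial function $f$ with no $k$-violation extends to a $k$-monotone function on $\bn$.
\end{fact}
\begin{proof}
Let $\ell(y)\le k$ be the largest number of points in a sequence $x^{(0)}\preceq x^{(1)}\preceq\cdots$ that lies below $y$ and has $f(x^{(j)})=(-1)^j$. Put $g(y)=-(-1)^{\ell(y)}$. Then $g$ extends $f$, since otherwise $y$ could be appended to its own longest sequence. Along a $k$-violation of $g$, the monotone function $\ell$ would start at $1$ or more and increase $k$ times, which is impossible.
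\end{proof}

\begin{fact}[Accelerated projected gradient; \cite{BT09}, {\cite[Theorem 10.34]{Bec17}}]\label{fact:fista}
Let $F$ be a convex function on a Euclidean space with $L$-Lipschitz gradient. Let $\Pi$ be the projection onto a closed convex set containing $0$, and let $\psi^*$ minimize $F$ on that set. There are universal constants $\theta_s$ such that the iteration $\psi^0=\xi^0=0$,
\[
\psi^{s+1}=\Pi\big(\xi^s-\nabla F(\xi^s)/L\big),\qquad \xi^{s+1}=\psi^{s+1}+\theta_s(\psi^{s+1}-\psi^s)
\]
satisfies $F(\psi^t)\le F(\psi^*)+2L\|\psi^*\|^2/t^2$ for all $t\ge1$.
\end{fact}

A \emph{random term} on $m$ variables is the conjunction of $w=\lceil\sqrt m\rceil$ conditions $x_i=1$, with the indices drawn independently and uniformly. It accepts $x$ with probability $2^{-w}(1+\frac1m\sum_ix_i)^w$, which gives the following.

\begin{fact}\label{fact:term}
If $|\sum_ix_i|\le4\sqrt m$, a random term accepts $x$ with probability $\Theta(2^{-w})$. Among $2^w$ independent random terms, the events that none accepts $x$ and that exactly one accepts $x$ each have probability $\Omega(1)$.
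\end{fact}

\section{The algorithm: Proof of Theorems~\ref{thm:main} and~\ref{thm:chain}}\label{sec:alg}

The algorithm rests on the following proposition, whose proof is deferred to Section~\ref{sec:closure}.

\begin{proposition}[Approximate closure]\label{prop:closure}
Let $0<\delta<1/2$ and $0<\eta\le\delta^2$. There are procedures {\tt descend} and {\tt above} that share a random seed, take a point $y$, and make at most
\[
Q=\exp\big(O(\eta^{-7/2}n^{1/4}\log(n/\eta))\big)
\]
membership queries to a set $A$. The procedure {\tt descend} either fails or returns a point $x\in A$ with $x\preceq y$. The procedure {\tt above} is non-adaptive and accepts or rejects. For a given seed, let $\Desc(A)$ and $\Abv(A)$ be the sets of $y$ on which they succeed and accept, respectively. There is an upset $G$, depending on $A$ and the seed, such that in expectation over the seed:
\begin{enumerate}
\item[(i)] $\E\,\mu(A\setminus G)\le2\delta$;
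\item[(ii)] $\E\,\mu(G\setminus\Desc(A))\le2\delta$ and $\E\,\mu(G\setminus\Abv(A))\le2\delta$;
\item[(iii)] for every fixed upset $U$, $\ \E\,\mu(\Abv(A)\setminus U)\le\frac2\delta\big(\mu(A\setminus U)+2\eta\big)$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:chain}}

Set $\delta=\eps/(8k)$. For part (a), take $\eta=\delta^2$ and run the following procedure.

\begin{framed}
\noindent{\tt find-chain}:
\begin{enumerate}
\item Draw $k$ independent seeds. Define $B_0=A_0$ and $B_j=A_j\cap\Desc(B_{j-1})$ for $1\le j\le k$, using the $j$-th seed for $B_j$. Membership in $B_j$ is evaluated recursively when needed.
\item Pick $x^{(k)}$ uniformly. If $x^{(k)}\notin B_k$, stop.
\item For $j=k,\dots,1$, let $x^{(j-1)}\in B_{j-1}$ be the point that {\tt descend} returns on $x^{(j)}$. Output $x^{(0)},\dots,x^{(k)}$.
\end{enumerate}
\end{framed}

Any output is a chain, and a run makes $O(kQ^k)$ queries. For $0\le j<k$, condition on the first $j$ seeds and let $G_j$ be the upset that Proposition~\ref{prop:closure} assigns to $B_j$. Put
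\[
X_0=A_0\setminus G_0,\qquad X_j=(A_j\cap G_{j-1})\setminus G_j\quad(0<j<k),\qquad X_k=A_k\cap G_{k-1}.
\]
These sets form a cover. Indeed, given a chain, let $j$ be the first index with $x^{(j)}\notin G_j$, or $j=k$ if there is none. If $j>0$ then $x^{(j)}\in G_{j-1}$ because $G_{j-1}$ is an upset. So $x^{(j)}\in X_j$.

For $j\ge1$, a point of $A_j\cap G_{j-1}$ lies in $B_j$ or in $G_{j-1}\setminus\Desc(B_{j-1})$. If the sets are $\eps$-linked, it follows that
\[
\eps\le\sum_{j=0}^k\mu(X_j)\le\mu(B_k)+\sum_{j=0}^{k-1}\Big(\mu(B_j\setminus G_j)+\mu(G_j\setminus\Desc(B_j))\Big).
\]
By (i) and (ii), $\E\,\mu(B_k)\ge\eps-4k\delta=\eps/2$. Hence $O(1/\eps)$ independent runs find a chain with probability at least $2/3$, within the claimed number of queries.

For part (b), take $\eta=\frac{\eps}{16}(\delta/2)^k\le\delta^2$ and define $B_j=A_j\cap\Abv(B_{j-1})$ instead. Membership in $B_k$ is now evaluated non-adaptively. If the sets are $\eps$-linked, the same argument gives $\E\,\mu(B_k)\ge\eps/2$.

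Now suppose there is no chain. Let $U_j$ be the upset of points lying above the last point of some chain for $A_0,\dots,A_j$. Then $A_0\subseteq U_0$, $A_j\cap U_{j-1}\subseteq U_j$, and $U_k=\emptyset$. Put $e_j=\E\,\mu(B_j\setminus U_j)$, so that $e_0=0$. Since $B_j\setminus U_j\subseteq\Abv(B_{j-1})\setminus U_{j-1}$, property (iii) gives $e_j\le\frac2\delta(e_{j-1}+2\eta)$. Therefore
\[
\E\,\mu(B_k)=e_k\le4\eta(2/\delta)^k=\eps/4 .
\]
The two cases are distinguished by $O(1/\eps)$ independent trials, each with fresh seeds and a fresh uniform point. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:other}}

Let $f$ be a function, possibly with erased values, and put $A_j=f^{-1}((-1)^j)$. The chains are exactly the $k$-violations, so there are none if $f$ has a $k$-monotone extension. For any cover, deleting $\bigcup_jX_j$ from the domain destroys all $k$-violations. By Fact~\ref{fact:extend}, some $k$-monotone function then agrees with $f$ on the rest of its domain. So if $f$ is $\eps$-far from $k$-monotone, the sets are $\eps$-linked, and Theorem~\ref{thm:chain} applies. The tester in part (a) rejects only when it finds a chain, so it is one-sided.

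Identify a family $\mathcal F$ with a subset of $\bn$. Members $x$ and $y$ are disjoint exactly when $x\preceq-y$. Take $A_0=\mathcal F$ and $A_1=-\mathcal F$. There is no chain if $\mathcal F$ is intersecting. Conversely, for every cover the family $\mathcal F\setminus(X_0\cup-X_1)$ is intersecting. \qed

\section{Approximate closures via isotonic regression}\label{sec:closure}

An \emph{edge field} is a tuple $\phi=(\phi_1,\dots,\phi_n)$ of real functions on $\bn$ in which $\phi_i$ does not depend on $x_i$. Its norm is given by $\|\phi\|^2=\sum_i\|\phi_i\|^2$. A \emph{flow} is a non-negative edge field, and it carries $\phi_i(x)$ units from $x^{i\to-1}$ to $x^{i\to1}$. The net inflow at $x$ is
\begin{equation}\label{eq:div}
\dv\phi(x)=\sum_ix_i\phi_i(x),\qquad\text{and}\qquad\la\dv\phi,g\ra=\sum_i\la\phi_i,\partial_ig\ra\ \text{ for all }g.
\end{equation}

\subsection{A flow of small norm}

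For $a:\bn\to[0,1]$, let $a^*$ be the element of least norm in the polyhedron $\{a+\dv\phi:\phi\text{ a flow}\}$.

\begin{lemma}\label{lem:iso}
\begin{enumerate}
\item[(a)] If $u=a+\dv\phi$ for a flow $\phi$, then $\|u-a^*\|^2\le\|u\|^2-\|a^*\|^2$.
\item[(b)] The function $a^*$ is monotone, and on each of its level sets it equals the average of $a$. In particular $0\le a^*\le1$.
\item[(c)] For every upset $U$, $\ \la a^*,\one_{U^c}\ra\le\la a,\one_{U^c}\ra$.
\item[(d)] There is a flow $\phi^*$ with $a+\dv\phi^*=a^*$ and $\|\phi^*\|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Minimality over a convex set gives $\la a^*,u-a^*\ra\ge0$, which implies (a).

Let $\phi$ be any flow with $a+\dv\phi=a^*$. Raising $\phi$ on one edge cannot decrease $\|a^*\|$, so $\partial_ia^*\ge0$ by (\ref{eq:div}). Where $\phi_i>0$ we may also lower it, so $\partial_ia^*=0$ there. Thus no flow crosses between level sets of $a^*$, which proves (b). Part (c) follows from (\ref{eq:div}), since $\partial_i\one_{U^c}\le0$.

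For (d), put $d=a^*-a$ and let $\phi^*$ be the flow of least norm with $\dv\phi^*=d$. The constraints are linear, so there is a Lagrange multiplier $g$ such that $\phi^*$ minimizes $\frac12\|\phi\|^2-\la\dv\phi,g\ra$ over all flows. By (\ref{eq:div}), $\phi_i^*=(\partial_ig)_+$. For $i\ne j$, averaging over $x_i$ and $x_j$ gives
\[
\la x_i\phi_i^*,x_j\phi_j^*\ra=\la\partial_j\phi_i^*,\partial_i\phi_j^*\ra .
\]
The map $t\mapsto t_+$ is non-decreasing. So at every point, each of $\partial_j\phi_i^*$ and $\partial_i\phi_j^*$ is zero or has the sign of $\partial_i\partial_jg$. The inner product is therefore non-negative, and
\[
1\ge\|d\|^2=\Big\|\sum_ix_i\phi_i^*\Big\|^2\ge\sum_i\|\phi_i^*\|^2.\qedhere
\]
\end{proof}

\subsection{Computing the flow locally}

\begin{lemma}\label{lem:solver}
Let $0<\sigma,\beta<1$. To each $a:\bn\to[0,1]$ one can associate a flow $\phi$ such that $u=a+\dv\phi$ satisfies
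\[
\|u-a^*\|^2\le10\big(\|a-T_{1-\sigma}a\|+\beta\big).
\]
Each value $\phi_i(x)$ is determined by the values of $a$ on a set of $(n/\beta)^{O(1/\sqrt{\sigma\beta})}$ points, and this set does not depend on $a$.
\end{lemma}

\begin{proof}
Write $T=T_{1-\sigma}$ and $\zeta=\|a-Ta\|\le1$. We first replace $T$ by a sparse operator, as in~\cite{AR94}. Let $\gamma=\beta/\sqrt n$ and $N=\lceil4n/\gamma^2\rceil$. Draw $z^1,\dots,z^N\in\bn$ with independent coordinates of mean $1-\sigma$. By Hoeffding's inequality and a union bound over $S\subseteq[n]$, some outcome satisfies
\[
\big|\lambda_S-(1-\sigma)^{|S|}\big|\le\gamma\ \text{ for all }S,\qquad\text{where }\lambda_S=\frac1N\sum_{r=1}^N\chi_S(z^r).
\]
Fix such an outcome and let $\tilde Tg(x)=\frac1N\sum_rg(x\circ z^r)$. This operator multiplies $\hat g(S)$ by $\lambda_S$. Applied to each component, it maps flows to flows.

For an edge field $\psi$ define $K\psi=\dv(\tilde T\psi)$. Then
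\[
\widehat{K\psi}(S)=\sum_{i\in S}\lambda_{S\setminus i}\,\hat\psi_i(S\setminus i).
\]
We have $s(1-\sigma)^{2(s-1)}\le\sum_{j\ge0}(1-\sigma)^{2j}\le1/\sigma$ for all $s\ge1$. Cauchy--Schwarz, applied for each $S$, therefore gives
\begin{equation}\label{eq:K}
\|K\|^2\le\frac2\sigma+2n\gamma^2\le\frac4\sigma,\qquad\big\|(1-\sigma)K\psi-T\dv\psi\big\|\le\gamma\sqrt n\,\|\psi\|=\beta\|\psi\|.
\end{equation}

We minimize over flows $\psi$ the function
\[
F(\psi)=\|a+K\psi\|^2+\beta\|\psi\|^2 .
\]
Its gradient is $L$-Lipschitz with $L=10/\sigma$. To bound the minimum, try $\psi=(1-\sigma)\phi^*$ with $\phi^*$ from Lemma~\ref{lem:iso}(d). By (\ref{eq:K}), the function $a+K\psi$ is within distance $\beta$ of $a+T(a^*-a)=Ta^*+(a-Ta)$. Its norm is thus at most $\|a^*\|+\zeta+\beta$. Since $\|a^*\|\le1$ and $\zeta+\beta\le2$, we obtain
\[
\min F\le\|a^*\|^2+\Delta,\qquad\text{where }\Delta=5(\zeta+\beta).
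\]
Every flow $\psi$ has $\|a+K\psi\|\ge\|a^*\|$, so the minimizer satisfies $\|\psi^*\|^2\le\Delta/\beta$. After $t=\lceil\sqrt{20/(\sigma\beta)}\,\rceil$ iterations, Fact~\ref{fact:fista} gives
\[
F(\psi^t)\le\min F+\frac{2L\Delta}{\beta t^2}\le\|a^*\|^2+2\Delta .
\]
Take $\phi=\tilde T\psi^t$. Lemma~\ref{lem:iso}(a) yields $\|u-a^*\|^2\le2\Delta$, as claimed.

It remains to check locality. Projection onto the set of flows takes the positive part of each entry, and
\[
\nabla F(\xi)_i=2\,\tilde T\partial_i(a+K\xi)+2\beta\xi_i .
\]
Hence each entry of $\psi^{s+1}$ or $\xi^{s+1}$ is a function of $O(nN^2)$ entries of $\psi^s$ and $\xi^s$ and of $O(N)$ values of $a$. The positions of these entries and values do not depend on $a$. Unfolding the $t$ iterations expresses $\phi_i(x)$ in terms of $(nN)^{O(t)}$ values of $a$.
\end{proof}

\subsection{Smoothing by downward noise}

Let $0<\rho\le1/\sqrt n$. Let $v\in\bn$ have independent coordinates, each equal to $-1$ with probability $\rho$. For $A\subseteq\bn$ define $\bar a(y)=\Pr_v[y\wedge v\in A]$.

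\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item[(a)] For $0<\sigma<1$, $\ \|\bar a-T_{1-\sigma}\bar a\|^2\le\sigma/\rho$.
\item[(b)] For every upset $G$, $\ \big|\la\bar a,\one_{G^c}\ra-\mu(A\setminus G)\big|\le2\rho\sqrt n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $y$. For $i$ with $y_i=1$, let $p_i^\pm=\Pr[y\wedge v\in A\mid v_i=\pm1]$. Then $\bar a(y)=(1-\rho)p_i^++\rho p_i^-$ and $\bar a(y^{i\to-1})=p_i^-$, so $|\partial_i\bar a(y)|\le\frac12(1-\rho)|p_i^+-p_i^-|$. The standardized coordinates of $v$ are orthonormal, and the coefficient of $\one_A(y\wedge v)$ on the $i$-th one is $\sqrt{\rho(1-\rho)}\,(p_i^+-p_i^-)$. By Bessel's inequality,
\[
\sum_{i:\,y_i=1}(\partial_i\bar a(y))^2\le\frac1{4\rho}.
\]
Since $\partial_i\bar a$ does not depend on $y_i$, averaging over $y$ gives $\sum_i\|\partial_i\bar a\|^2\le1/(2\rho)$. The claim follows from $(1-(1-\sigma)^{|S|})^2\le\sigma|S|$.

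(b) Let $y$ be uniform and $x=y\wedge v$. The law of $x$ has density $\prod_i(1-\rho x_i)$. Its total variation distance from $\mu$ is at most $\frac12\big((1+\rho^2)^n-1\big)^{1/2}\le\rho\sqrt n$. As $G$ is an upset, the probability $\la\bar a,\one_{G^c}\ra=\Pr[x\in A,\,y\notin G]$ differs from $\Pr[x\in A\setminus G]$ by at most
\[
\Pr[y\in G,\,x\notin G]=\mu(G)-\Pr[x\in G]\le\rho\sqrt n .
\]
In turn, $\Pr[x\in A\setminus G]$ is within $\rho\sqrt n$ of $\mu(A\setminus G)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:closure}}

Set
\[
\rho=\frac{\eta}{4\sqrt n},\qquad\beta=\frac{\eta^2}{30},\qquad\sigma=\beta^2\rho,\qquad M=\lceil\beta^{-2}\rceil .
\]
The seed consists of independent copies $v^1,\dots,v^M$ of $v$, together with independent coins for the walk described below. Define
\[
a(y)=\frac1M\sum_{r=1}^M\one_A(y\wedge v^r).
\]
Let $\phi$ and $u$ be given by Lemma~\ref{lem:solver}, and let $G=\{a^*\ge\delta\}$. This is an upset by Lemma~\ref{lem:iso}(b).

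\begin{framed}
\noindent{\tt above}$(y)$: Accept if $u(y)\ge\delta/2$.

\medskip
\noindent{\tt descend}$(y)$: Start at $x=y$ and repeat:
\begin{enumerate}
\item If $a(x)>0$, return a point $x\wedge v^r$ that belongs to $A$.
\item Otherwise let $s(x)=u_-(x)+\sum_{i:\,x_i=1}\phi_i(x)$, and fail if $s(x)=0$. For each $i$ with $x_i=1$, move to $x^{i\to-1}$ with probability $\phi_i(x)/s(x)$. Fail with the remaining probability $u_-(x)/s(x)$.
\end{enumerate}
\end{framed}

The walk visits at most $n+1$ points, and $1/\sqrt{\sigma\beta}=O(\eta^{-7/2}n^{1/4})$. Both procedures therefore meet the query bound, and {\tt above} is non-adaptive.

We record two error estimates. For each $y$, $a(y)$ has mean $\bar a(y)$ and variance at most $1/M$, so $\E\|a-\bar a\|\le\beta$. Since $I-T_{1-\sigma}$ has norm at most $1$, Lemma~\ref{lem:smooth}(a) gives $\E\|a-T_{1-\sigma}a\|\le2\beta$. By Lemma~\ref{lem:solver} and Lemma~\ref{lem:smooth}(b),
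\begin{equation}\label{eq:errors}
\E\|u-a^*\|\le\sqrt{30\beta}=\eta,\qquad
\E\max_{U\text{ upset}}\big|\la a,\one_{U^c}\ra-\mu(A\setminus U)\big|\le2\rho\sqrt n+\beta\le\eta .
\end{equation}

{\it Property (i).} By Lemma~\ref{lem:iso}(b), $\la a,\one_{G^c}\ra=\la a^*,\one_{G^c}\ra\le\delta$. By (\ref{eq:errors}), $\E\,\mu(A\setminus G)\le\delta+\eta\le2\delta$.

{\it Property (ii).} On $G\setminus\Abv(A)$ we have $|u-a^*|\ge\delta/2$. So the expected measure of this set is at most $2\eta/\delta\le2\delta$.

For {\tt descend}, fix $v^1,\dots,v^M$ and let $p(y)$ be the probability that the walk from $y$ fails. Start a walk of weight $u_+(y)$ from every $y$, and let $m(x)$ be the expected total weight that visits $x$. We claim that
\begin{equation}\label{eq:visit}
m(x)\le u_+(x)+\sum_{i:\,x_i=-1}\phi_i(x).
\end{equation}
If $a(x)=0$, the identity $u=a+\dv\phi$ says that the right side of (\ref{eq:visit}) equals $s(x)$. So (\ref{eq:visit}) at $x$ implies that weight at most $\phi_i(x)$ moves down the $i$-th edge, and weight at most $u_-(x)$ fails at $x$. If $a(x)>0$, no weight moves on or fails. Hence (\ref{eq:visit}) follows by induction from the top of the cube.

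Summing the failed weight gives $\la u_+,p\ra\le\|u_-\|$. Since $a^*\ge0$, we have $u_-\le|u-a^*|$. Also $\delta\one_G\le a^*\le u_++|u-a^*|$. Therefore
\[
\delta\la\one_G,p\ra\le\la u_+,p\ra+\|u-a^*\|\le2\|u-a^*\| .
\]
Taking expectations, $\E\,\mu(G\setminus\Desc(A))\le2\eta/\delta\le2\delta$.

{\it Property (iii).} By Lemma~\ref{lem:iso}(b) and (c),
\[
\tfrac\delta2\,\mu(\Abv(A)\setminus U)\le\la a^*,\one_{U^c}\ra+\|u-a^*\|\le\la a,\one_{U^c}\ra+\|u-a^*\| .
\]
By (\ref{eq:errors}), the right side has expectation at most $\mu(A\setminus U)+2\eta$. \qed

\section{The lower bound: Proof of Theorem~\ref{thm:lb}}\label{sec:lb}

Choose $r\ge0$ with $k\in\{2r+2,2r+3\}$. Split the input into $z\in\bits^{2r+1}$ and $x\in\bits^{n_0}$, where $n_0=n-2r-1$. Let $|z|$ be the number of ones in $z$. Our functions have the form
\[
f(z,x)=\begin{cases}h(x)&\text{if }|z|=2r,\\(-1)^{|z|}&\text{otherwise.}\end{cases}
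\]

To draw $h$, pick a uniformly random set $R\subseteq[n_0]$ of $m=\lceil\sqrt n\rceil$ \emph{action} coordinates. The other $n_1=n_0-m$ are \emph{control} coordinates. Draw $2^w$ independent random terms on the control coordinates, where $w=\lceil\sqrt{n_1}\rceil$, and an independent uniform sign $b_\tau$ for each term $\tau$.

A point $x$ lies in \emph{cell} $\tau$ if its control coordinates sum to at most $\sqrt{n_1}$ in absolute value and $\tau$ is the only term that accepts it. The point is \emph{low} if $\sum_{i\in R}x_i<-\sqrt m$, and \emph{high} if $\sum_{i\in R}x_i>\sqrt m$. In cell $\tau$, set $h=b_\tau$ on low points. On its high points, set $h=-b_\tau$ under $\Dyes$ and $h=b_\tau$ under $\Dno$. Everywhere else set $h=-1$.

\begin{proposition}\label{prop:far}
Every $f$ drawn from $\Dyes$ is $k$-monotone. For an absolute constant $c>0$, a draw from $\Dno$ is $c2^{-k}$-far from $k$-monotone with probability at least $c$.
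\end{proposition}

\begin{proposition}\label{prop:close}
For any $q$ fixed queries, the distributions of the answers under $\Dyes$ and $\Dno$ have total variation distance at most $q^22^{-\Omega(n^{1/4})}$.
\end{proposition}

A constant number of repetitions reduces the error of a tester to $c/4$. By Proposition~\ref{prop:far}, its acceptance probabilities on $\Dyes$ and $\Dno$ then differ by at least $c/2$. Theorem~\ref{thm:lb} now follows from Proposition~\ref{prop:close}.

\subsection{Proof of Proposition~\ref{prop:far}}

Consider a draw from $\Dyes$, and suppose $x\preceq y\preceq x'$ with $h(x)=h(x')=1$. Terms are monotone, so all three points lie in the same cell. In that cell $h$ equals $1$ exactly on the low points or exactly on the high points. Hence $h(y)=1$.

A $k$-violation of $f$ contains at least $r+2$ points of value $1$, and each has $|z|\in\{0,2,\dots,2r\}$. Two successive such points therefore have the same $z$, as does the point of value $-1$ between them. This is impossible if $|z|<2r$, and we have just excluded it for $|z|=2r$.

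Now consider $\Dno$. By Fact~\ref{fact:term}, the expected measure of the union of the cells with $b_\tau=1$ is $\Omega(1)$. So this measure is $\Omega(1)$ with probability $\Omega(1)$. Fix a setting of the control coordinates in such a cell, and partition $\bits^R$ into symmetric chains. Of these, $\Omega(2^m/\sqrt m)$ reach coordinate sum at least $3\sqrt m$. Each such chain has $\Omega(\sqrt m)$ low points, $\Omega(\sqrt m)$ high points, and $\Omega(\sqrt m)$ points in between. Altogether we obtain $\Omega(2^{n_0})$ disjoint triples $x\preceq y\preceq x'$ on which $h$ takes the values $1,-1,1$.

Fix a maximal chain $z^0\preceq\cdots\preceq z^{2r+1}$. Each triple gives the sequence
\[
(z^0,x),\ \dots,\ (z^{2r},x),\ (z^{2r},y),\ (z^{2r},x'),\ (z^{2r+1},x')
\]
of $2r+4\ge k+1$ points, on which $f$ alternates starting from $1$. These sequences are disjoint, so $f$ is $\Omega(2^{-k})$-far from $k$-monotone. \qed

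\subsection{Proof of Proposition~\ref{prop:close}}

Fix $R$ and the terms, and suppose no cell contains both a low and a high queried point. In both distributions, the queried low or high points of each cell then share one uniform sign, independently across cells. So the answers are identically distributed.

It thus suffices to show that two fixed points $x,y$ are low and high in a common cell with probability $2^{-\Omega(n^{1/4})}$. Let $d$ be their Hamming distance.

Suppose $d\le n^{3/4}/10$. The points must differ on at least $\ell=\lceil\sqrt m\rceil$ coordinates of $R$. This has probability at most
\[
\binom d\ell\Big(\frac m{n_0}\Big)^\ell\le\Big(\frac{edm}{\ell n_0}\Big)^\ell\le2^{-\ell}.
\]

Suppose $d>n^{3/4}/10$. Fix any $R$ for which both control sums are at most $\sqrt{n_1}$ in absolute value. At least $(d-m-\sqrt{n_1})/2\ge d/4$ control coordinates have $x_i=1$ and $y_i=-1$. By Fact~\ref{fact:term}, some term accepts both points with probability at most
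\[
2^w\cdot O(2^{-w})\Big(1-\frac d{4n}\Big)^w=2^{-\Omega(n^{1/4})}.\tag*{$\square$}
\]

\section{A lower bound for local correction: Proof of Theorem~\ref{thm:corr}}\label{sec:corr}

Let $w=\lceil\sqrt n\rceil$. Call $\{p\in\bn:|\sum_ip_i|\le4\sqrt n\}$ the \emph{band}. A list of terms defines a monotone function that equals $-1$ below the band, $1$ above it, and the disjunction of the terms inside it. Make the following random choices, independently of the seed $\omega$.
\begin{itemize}
\item Draw a list $\mathcal T$ of $2^w$ random terms. Let $f_0$ be its function.
\item Draw $x$ uniformly subject to $|\sum_ix_i|\le\sqrt n$. Draw a uniform set $R$ of $w$ coordinates on which $x$ is $-1$, and raise them to obtain $y\succeq x$. The point $y$ lies in the band.
\item Draw a random term $\tau$ conditioned on accepting $x$. Let $f_1$ be the function of $\mathcal T$ with $\tau$ inserted at a uniformly random position.
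\end{itemize}
Let $Y$ be the set of points within Hamming distance $n/4$ of $x$ that equal $1$ on at least half of $R$. Define $f$ to equal $f_0$ on $Y$ and $f_1$ elsewhere. Note that $f_0$ and $f_1$ differ only at points of the band that $\tau$ accepts.

\medskip
{\it From $x$, the function $f$ looks like $f_1$.} Given $x$, the run of the algorithm on $(f_1,x)$ is independent of $R$. A query in the band within distance $n/4$ of $x$ raises at most a $1/4+o(1)$ fraction of the $-1$ coordinates of $x$. By Hoeffding's inequality it lies in $Y$ with probability $2^{-\Omega(w)}$. So $g_{f,\omega}(x)=g_{f_1,\omega}(x)$ except with probability $q2^{-\Omega(w)}$.

\medskip
{\it From $y$, the function $f$ looks like $f_0$.} Given $y$, the run on $(f_0,y)$ is independent of $(R,\tau)$, and $R$ is a uniform $w$-subset of the $1$ coordinates of $y$. Consider a query $p$ in the band. If $p$ lowers at least $n/10$ coordinates of $y$, then $\tau$ accepts it with probability at most $(4/5+o(1))^w$. Otherwise $p$ is within distance $n/5+O(\sqrt n)\le n/4$ of $x$, and it keeps at least a $4/5-o(1)$ fraction of the ones of $y$. In that case $p\in Y$ except with probability $2^{-\Omega(w)}$. So $g_{f,\omega}(y)=g_{f_0,\omega}(y)$ except with probability $q2^{-\Omega(w)}$.

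\medskip
Let $\mathcal E$ be the event that no term of $\mathcal T$ accepts $y$. By Fact~\ref{fact:term}, $\Pr[\mathcal E]\ge c_1$ for an absolute constant $c_1>0$. On $\mathcal E$ we have $f_0(y)=-1$ and $f_1(x)=1$, and $\tau$ is the only term that accepts $x$.

The point $y$ is independent of $f_0$ and has bounded density with respect to $\mu$. By hypothesis (ii), $\Pr[\mathcal E,\ g_{f_0,\omega}(y)=1]=O(c)$.

Next, compare the law of the enlarged list and $x$ with the law of $2^w+1$ independent random terms and a uniform point. On outcomes where exactly one term accepts $x$, the ratio of the two laws is
\[
O\Big(\frac1{(2^w+1)\Pr[\text{a random term accepts }x]}\Big)=O(1)
\]
by Fact~\ref{fact:term}. So (ii) also gives $\Pr[\mathcal E,\ g_{f_1,\omega}(x)=-1]=O(c)$.

With probability at least $c_1-O(c)-q2^{-\Omega(w)}$, we therefore have $g_{f,\omega}(x)=1$ and $g_{f,\omega}(y)=-1$, and so $g_{f,\omega}$ is not monotone. Since $f$ is independent of $\omega$, hypothesis (i) bounds this probability by $c$. For $c$ small enough it follows that $q=2^{\Omega(\sqrt n)}$. \qed

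\end{document}
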